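\documentclass[11pt, a4paper]{amsart}
\usepackage{mathpazo}
\usepackage{a4wide}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hb}{\mathrm{H}_\mathrm{b}}
\newcommand{\hbc}{\mathrm{H}_\mathrm{cb}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\se}{\subseteq}
\newcommand{\inv}{^{-1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Lattices above twice the rank]{The bounded cohomology of lattices above twice the rank}
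\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lattice in a semisimple Lie group of real rank $r\geq 1$ with finite center has infinite-dimensional bounded cohomology in every degree $n>2r$. We deduce this from a failure of the Hausdorff property, which also occurs for unitary and uniformly convex coefficients.
\end{abstract}

\maketitle

\section{Introduction}
In low degrees, the bounded cohomology of a lattice of higher rank is very rigid. Let $\Gamma$ be a lattice in a simple Lie group $G$ of real rank $r$. Extending the degree two theorem of Burger--Monod~\cite{BuM}, Monod~\cite{Mo1} proved that the restriction $\hbc^n(G,\RR)\to\hb^n(\Gamma,\RR)$ is an isomorphism for $n<2r$.

The literature says little about the degrees above $2r$, even in rank one. For a non-abelian free group $F$, Soma~\cite{So} showed that $\hb^3(F,\RR)$ is not Hausdorff; see~\cite{FFPS} for an extension. Bucher--Monod~\cite{BM1} and Heuer~\cite{Heu} examined the first candidates in degree four, the cup products of Brooks classes, and found that they vanish. More vanishing results followed~\cite{AB, BF}, and the lack of information in higher degrees is recorded again in~\cite{Bra}.

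\smallskip

We treat all degrees above $2r$, in every rank.

\begin{thm}\label{thm:real}
Let $\Gamma$ be a lattice in a connected semisimple Lie group with finite center and real rank $r\geq 1$.

Then $\hb^n(\Gamma,\RR)$ is infinite-dimensional for every $n>2r$.
\end{thm}

For instance, $\hb^n(\mathrm{SL}_d(\ZZ),\RR)$ is infinite-dimensional for all $d\geq2$ and $n\geq 2d-1$. The lattice need not be uniform or irreducible. Free groups are included as the case $r=1$. Our main concern is however higher rank, where irreducible lattices have neither unbounded quasimorphisms nor infinite quotients with infinite kernel from which classes could be pulled back.

\medskip

The starting point is the description of Brooks quasimorphisms~\cite{Bro} used in~\cite{BM1}. The counting function is a sum over the sub-paths of a segment, and its coboundary only involves those that straddle one point. We replace sub-paths by cubes in a maximal flat and use cubes of many different sizes at once. The set of sizes is itself a line, on which the same construction can be performed. Each repetition gains one degree, and we obtain Euclidean cochains that are large but have a small coboundary. These are then copied into $\Gamma$ by placing random markers in $\Gamma\backslash G$.

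The method is almost indifferent to coefficients. A Banach space has \textbf{non-trivial type} if there are $p>1$ and $T$ such that
\begin{equation}\label{eq:type}
\EE\,\Big\|\sum_i\varepsilon_i v_i\Big\|\leq T\Big(\sum_i\|v_i\|^p\Big)^{1/p}
\end{equation}
for all finite families of vectors $v_i$, where the $\varepsilon_i$ are independent uniform signs. This property passes to the dual and holds for all uniformly convex spaces~\cite[Ch.~13]{DJT}.

\begin{thm}\label{mainthm}
Let $G$ be a connected semisimple Lie group of real rank $r\geq1$, with trivial center and no compact factors. Let $\Gamma<G$ be a lattice acting by linear isometries on a Banach space $E\neq0$ of non-trivial type.

Then $\hb^n(\Gamma,E)$ is not Hausdorff for any $n>2r$. In particular, its classes of semi-norm zero form an infinite-dimensional space.
\end{thm}

Theorem~\ref{thm:real} follows upon dividing out the maximal compact normal subgroup. This replaces the lattice by a quotient with finite kernel, which has the same real bounded cohomology.

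Theorem~\ref{mainthm} applies to every non-zero unitary representation, for instance to $\ell^2(\Gamma)$. It also gives the higher-degree counterpart of the degree two theorem of Bestvina--Bromberg--Fujiwara~\cite{BBF}.

\begin{cor}
Let $\Gamma$ be an acylindrically hyperbolic group without non-trivial finite normal subgroups, acting by linear isometries on a Banach space $E\neq0$ of non-trivial type.

Then $\hb^n(\Gamma,E)$ is infinite-dimensional for every $n\geq3$.
\end{cor}

\begin{proof}
There is a hyperbolically embedded free subgroup $F<\Gamma$ of rank two~\cite[2.24]{DGO}, \cite{Os}. By~\cite{FPS}, every class in the kernel of $\hb^n(F,E)\to\mathrm{H}^n(F,E)$ is the restriction of a class in $\hb^n(\Gamma,E)$. Now $\mathrm{H}^n(F,E)=0$, and $F$ is a lattice in $\mathrm{PSL}_2(\RR)$.
\end{proof}

Our argument does not address the degree $2r$ itself, nor the existence of classes of positive semi-norm. We now turn to the proof of Theorem~\ref{mainthm}, whose notation is kept throughout.

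\section{Preliminaries}
A \textbf{$q$-chain} on a set is a finite linear combination $z=\sum z(\tau)\,\tau$ of $(q+1)$-tuples. Cochains are extended linearly to chains, and $du=u\circ\partial$. We write $x*z$ for the chain obtained by putting $x$ in front of each tuple, so that $\partial(x*z)=z-x*\partial z$ when $q\geq 1$.

The space $\hb^n(\Gamma,E)$ is the cohomology of the complex $\ell^\infty(\Gamma^{\bullet+1},E)^\Gamma$. It is Hausdorff when the coboundaries form a closed subspace. In that case the open mapping theorem provides $C_0$ such that
\begin{equation}\label{eq:open}
\text{every $n$-coboundary $c$ has a primitive of norm at most $C_0\|c\|$;}
\end{equation}
compare~\cite{MM}. We shall contradict~\eqref{eq:open}. The last assertion of Theorem~\ref{mainthm} then follows, because the range of an operator between Banach spaces is closed as soon as it has finite codimension in its closure.

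We fix $p>1$ and $T$ such that~\eqref{eq:type} holds in the dual $E^*$. We also fix unit vectors $e\in E$ and $e^*\in E^*$ with $\langle e,e^*\rangle=1$.

\medskip

Let $X=G/K$ be the symmetric space, with base point $o$. Let $A=\exp\fa$ be a maximal split subgroup such that $Ao$ is a maximal flat. We denote by $\Phi$ the restricted roots, by $W$ the Weyl group, by $M$ the centralizer of $A$ in $K$ and by $N$ the \emph{normalizer} of $A$ in $G$. A \textbf{flat} always means a maximal flat $F_g=gAo$; it determines the coset $gN$. The simple roots identify $\fa$ with $\RR^r$. Thus each root has integer coefficients, all of the same sign. We write $|x|$ for the sup-norm and put $\one=(1,\dots,1)$.

We endow $G$ with a left-invariant Riemannian metric and denote by $B_\rho$ the closed $\rho$-ball at the identity. The Haar measure is normalized so that it induces a probability measure $\mu$ on $\Gamma\backslash G$. Finally, we choose a Borel fundamental domain $\mathcal D$ and define $\kappa\colon G\to\Gamma$ by $g\in\kappa(g)\mathcal D$.

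\section{The geometry of flat tuples}
A tuple in $X$ is \textbf{$R$-flat} if it lies within distance $R$ of some flat. Any tuple in its convex hull is then $R$-flat too. The first lemma is a coarse version of the reduction to aligned chains in trees~\cite{BM2} and to flatmates in buildings~\cite{Mo2}. Its nerve argument is adapted from Monod's proof in~\cite{Mo2}.

\begin{lem}\label{lem:flat}
There is an equivariant chain map $\Pi$ from chains on $\Gamma$ to chains on $X$, and an equivariant homotopy $H$ with $\sigma o-\Pi\sigma=\partial H\sigma+H\partial\sigma$, such that the following hold for $\sigma\in\Gamma^{q+1}$.
\begin{enumerate}[label=(\roman*)]
\item The chains $\Pi\sigma$ and $H\sigma$ have their vertices in the convex hull of $\sigma o$, and their $\ell^1$-norms are bounded in terms of $q$.
\item All tuples of $\Pi\sigma$ are $R_q$-flat, where $R_q$ does not depend on $\sigma$.
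\end{enumerate}
\end{lem}

\begin{proof}
We claim that there is $R_*$ such that, for any flat $F$ and $x\in X$, the $R_*$-neighbourhoods of $|W|$ flats through $x$ cover $F$. For each Weyl chamber at infinity of $F$, take the flat through $x$ having this chamber in its boundary. Consider a point of $F$. We can assume that it is $o$, that $F=Ao$ and that $x=k\exp(v)o$ with $k\in K$ and $v$ dominant. Let $U^\pm$ be the unipotent subgroups of the positive and negative roots. The $W$-translates of the open Bruhat cell cover the compact space $G/MAU^+$. Hence $k=wub$, where $w\in N\cap K$ and where $u\in U^-$ and $b\in MAU^+$ lie in fixed compact sets. As $\exp(-v)b\exp(v)$ is bounded, $x$ is at bounded distance from $wu\exp(v)o$. The ray $t\mapsto wu\exp((1-t)v)o$ starts at the latter point, passes at bounded distance from $o$, and ends in the boundary of $F$. The asymptotic ray issuing from $x$ stays at bounded distance from it and lies in one of our flats. This proves the claim.

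Set $\Pi\gamma=\gamma o$. We define the integral chain $\Pi\sigma$ by induction on $q$, for one $\sigma$ in each $\Gamma$-orbit. Let $C$ be the convex hull of $\sigma o$ and pick $x\in C$. The reduced cycle $\Pi\partial\sigma$ has a bounded number of tuples. For each of them, take the open $(R_{q-1}+1)$-neighbourhood of a flat witnessing~(ii). Take also the open $(R_{q-1}+1+R_*)$-neighbourhoods of the corresponding flats through $x$. Intersecting with $C$, we obtain a bounded number of convex sets, open in $C$, whose union is star-shaped about $x$. Their nerve is therefore contractible.

Form a finite set consisting of the vertices of $\Pi\partial\sigma$ and of one point in each non-empty intersection of these convex sets. Its subsets that lie in one of the convex sets form a simplicial complex. This complex is covered by simplices with the same nerve, so it is contractible and $\Pi\partial\sigma$ bounds an integral chain $\Pi\sigma$ in it. Only finitely many combinatorial situations occur; hence $\Pi\sigma$ can be chosen of bounded norm.

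Finally, let $H=0$ in degree zero and $H\sigma=\sigma_0o*(\sigma o-\Pi\sigma-H\partial\sigma)$ in higher degrees.
\end{proof}

The flat near an $R$-flat tuple is not unique, but it is almost unique well inside the tuple.

\begin{lem}\label{lem:two}
Given $R$ and $n$, there is $C$ with the following property. Let $\tau$ be an $n$-tuple lying within distance $R$ of two flats $F_g$ and $F'$. Let $g\exp(v_l)o$ be the projections of its vertices to $F_g$, and put
$$\dep(v)=\min_{\alpha\in\Phi}\ \max_l\ \alpha(v_l-v)\qquad(v\in\fa).$$
Then $F'=hF_g$ for some $h\in G$ which moves the vertices of $\tau$ by at most $C$ and satisfies
$$d\big(hg\exp(v),\,g\exp(v)\big)\leq Ce^{-\dep(v)}\quad\text{whenever }\dep(v)\geq C.$$
\end{lem}

\begin{proof}
Assume $g=1$. All bounds below depend only on $G$, $R$ and $n$. Write $F'=h_0Ao$ and let $h_0\exp(v'_l)o$ be the projections of $\tau$ to $F'$. Define $L,L'\colon\RR^n\to\fa$ by $L\lambda=\sum\lambda_lv_l$ and $L'\lambda=\sum\lambda_lv_l'$. By convexity of the distance, $\exp(L\lambda)o$ and $h_0\exp(L'\lambda)o$ are $2R$-close for every probability vector $\lambda$. The Cartan projection of a segment is a Lipschitz function of its endpoints~\cite[2.3]{Ka}. Hence, for each difference $\eta$ of probability vectors, there is $w\in W$ such that $L\eta-wL'\eta$ is bounded.

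Apply this to $n|W|$ fixed differences in general position in the hyperplane $\sum\eta_l=0$. One and the same $w$ must serve for a basis of this hyperplane. After multiplying $h_0$ on the right by an element of $N$, all $v_l-v'_l$ are therefore bounded. Thus the conjugates $h_v=\exp(-v)h_0\exp(v)$ stay in a fixed compact set when $v$ ranges over the convex hull $\Omega$ of the $v_l$.

If $\dep$ takes no large value, then $h=h_0$ will do. Otherwise every root varies by a large amount on $\Omega$. A linear form is small relative to its maximum only on a small proportion of the differences $\eta$. Hence there are $v^\pm\in\Omega$ such that all $|\alpha(v^+-v^-)|$ are large. For the rest of this proof, call positive the roots that are positive on $v^+-v^-$, and define $U^\pm$ accordingly.

Let $\zeta$ be a unit vector in the top exterior power of $\mathrm{Lie}(U^-)$, inside the exterior algebra of $\mathrm{Lie}(G)$ with its Cartan inner product. Put $\psi(y)=\langle y\zeta,\zeta\rangle$ for $y\in G$. This function is invariant under conjugation by $A$. By the Bruhat decomposition, it is non-zero exactly on the open cell $U^+U^-MA$. Passing from $h_{v^+}\zeta$ to $h_{v^-}\zeta$ multiplies all weight components orthogonal to $\zeta$ by large factors. Since both vectors have norm bounded above and below, $|\psi(h_0)|$ is bounded below.

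It follows that the $h_v$ with $v\in\Omega$ stay in a fixed compact subset of the open cell. Write $h_0\in u^+u^-MA$ and set $h=u^+u^-$, so that $hAo=F'$. The conjugates $\exp(-v)u^\pm\exp(v)$ are bounded for $v\in\Omega$, whence $h$ moves $\tau$ by a bounded amount. Moreover, the root components $Y_\alpha$ of $\log u^\pm$ satisfy $\|Y_\alpha\|=O(e^{\alpha(v_l)})$ for all $l$. Therefore $e^{-\alpha(v)}\|Y_\alpha\|=O(e^{-\dep(v)})$, which is the required estimate.
\end{proof}

Lastly, distant pieces of flats rarely come close to each other in $\Gamma\backslash G$.

\begin{lem}\label{lem:return}
Let $\cO\se G$ be a bounded Borel set and let $N_1\se N$ be compact.
\begin{enumerate}[label=(\roman*)]
\item There is $C$ such that, if $d(h,1)\geq C$, then the set of $g\in\cO$ for which $\Gamma g$ meets $ghN_1B_\rho$ has measure at most $C\rho$.
\item The measure of the set of $g\in\cO$ for which $(\Gamma\setminus\{1\})g$ meets $gB_\rho N_1B_\rho$ tends to zero with $\rho$.
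\end{enumerate}
\end{lem}

\begin{proof}
(i) We can assume that $\rho$ is small. By the Cartan decomposition of $h$, there is a nilpotent unit vector $Y$ such that $Y'=\Ad(h\inv)Y$ is as small as we wish. Given $g$ near $\cO$, consider $g\exp(tY)$ for $t$ in a short fixed interval. If this point belongs to our set, then for some $\gamma\in\Gamma$ we have
$$c(t):=\exp(-tY')\,(gh)\inv\gamma g\,\exp(tY)\in N_1B_\rho.$$
For a given $g$, only boundedly many $\gamma$ can occur, because $g\inv\gamma\inv\gamma'g$ is bounded for any two of them. The velocity of $c$, translated to the identity, is $Y-\Ad(c(t)\inv)Y'$. The Lie algebra of $N$ consists of semisimple elements, so it lies at positive distance from the nilpotent unit vectors. Thus the image of $c$ in $N\backslash G$ has speed bounded below and bounded acceleration. Hence $c$ spends time $O(\rho)$ in $N_1B_\rho$, and we conclude by Fubini's theorem.

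(ii) Only finitely many $\gamma\neq1$ are involved. It suffices to see that $\{g:g\inv\gamma g\in N\}$ is null for each of them. Otherwise this set is all of $G$ by analyticity, and $N$ contains a non-trivial normal subgroup of $G$. This is excluded by our assumptions on $G$.
\end{proof}

\section{A large primitive on a flat}
This section takes place in $\fa=\RR^r$ with the roots $\Phi$. It applies in particular to the line $\RR$ with the two forms $\pm x$.

Let $Q=c+[-\ell,\ell]^r$ be a cube; we write $kQ$ for the concentric cube of radius $k\ell$. A tuple or finite set $\tau$ \textbf{encloses} $Q$ if $\max_\tau\alpha>\max_Q\alpha$ for every $\alpha\in\Phi$. It \textbf{falls short} of $Q$ if it lies in one of the $2r$ half-spaces $\pm(x^s-c^s)\leq\ell$, where $x^s$ denotes the $s$-th coordinate.

A \textbf{pattern} of degree $m\geq1$ consists of finitely many cubes $Q_i$ with centers $c_i$ and radii $\ell_i$, alternating real $m$-cochains $u_i$, and $m$-chains $z_i$, such that:
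\begin{enumerate}[label=(P\arabic*)]
\item $u_i(\tau)=0$ unless $\tau$ encloses $6Q_i$;
\item every tuple of $\partial z_i$ falls short of $Q_i$.
\end{enumerate}
The cubes need not be distinct. The pattern is \textbf{anchored} if moreover:
\begin{enumerate}[label=(P\arabic*), start=3]
\item $u_i(\tau)=0$ unless $\tau$ has a vertex in $Q_i$;
\item $u_i(\tau)$ depends only on the positions of the vertices of $\tau$ relative to finitely many affine hyperplanes, and $u_i$ is constant near each tuple of $z_i$.
\end{enumerate}
We measure a pattern by the three numbers
$$\Delta=\sup_\sigma\sum_i|du_i(\sigma)|,\qquad Z=\sum_\tau\Big(\sum_i|z_i(\tau)|^p\Big)^{1/p},\qquad S=\sum_i|u_i(z_i)|.$$

\begin{prop}\label{prop:pattern}
For every $n>2r$, there are anchored patterns of degree $n-1$ on $\fa$ with $\Delta\leq1$, $Z\leq1$ and $S$ arbitrarily large.
\end{prop}

The proof rests on the next lemma. It replaces a tuple by the scales at which its points separate, a device reminiscent of the Erd\H{o}s--Hajnal stepping-up lemma in Ramsey theory~\cite[\S4.7]{GRS}.

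\begin{lem}\label{lem:step}
To every pattern of degree $m$ on $\RR$ one can associate an anchored pattern of degree $m-1+2r$ on $\fa$ with
$$\Delta'\leq C\Delta,\qquad Z'\leq CZ,\qquad S'\geq S-\Delta Z,$$
where $C$ depends only on $m$ and $r$.
\end{lem}

\begin{proof}
A \textbf{flag} is a sequence $A_0\se\dots\se A_q$ of non-empty finite subsets of $\fa$. Barycentric subdivision is the chain map from tuples to flags given by
$$\sd(x_0,\dots,x_q)=\sum_{\pi}\mathrm{sign}(\pi)\,\big(\{x_{\pi0}\}\se\{x_{\pi0},x_{\pi1}\}\se\cdots\big).$$
The new cochains will be cup products on flags, composed with $\sd$.

\medskip
\textbf{First step: a cocycle attached to a cube $Q$.} Give each root the \textbf{colour} $(s,\pm)$, where $s$ is the position of its last non-zero coefficient and $\pm$ is the sign of that coefficient. Order these $2r$ colours and add a last colour $\infty$. A root $\alpha$ \textbf{confines} a finite set $A'$ if $\max_{A'}\alpha\leq\max_{6Q}\alpha$. We colour $A'$ as follows. If some of the roots $\pm x^s$ confine $A'$, take the first of their colours. Failing that, take the first colour of any root that confines $A'$. If there is none, then $A'$ encloses $6Q$ and receives the colour $\infty$.

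Let $\beta_Q(A_0,\dots,A_{2r})$ be the signature of the sequence of colours if they are all distinct, and $0$ otherwise. This is a cocycle, being pulled back from the top cochain of a $2r$-simplex. There is $\Lambda\geq6$, depending only on $\Phi$, such that
\begin{equation}\label{eq:supp}
\beta_Q(A_0,\dots,A_{2r})\neq0\quad\Longrightarrow\quad A_0\se\Lambda Q\ \text{ and }\ A_{2r}\text{ encloses }6Q.
\end{equation}
Indeed, the colour $\infty$ must occur. Moreover, $A_0$ is confined by roots of all $2r$ colours, and this bounds the coordinates of its points one after the other.

\medskip
\textbf{Second step: the tree of scales.} Let $t_0<\dots<t_J$ list the vertices of all the given $z_i$ together with all the points $c_i-3\ell_i$ and $c_i\pm2\ell_i$. We write simply $j$ for $t_j$. Let $a_i<b_i$ be the indices of $c_i-2\ell_i$ and $c_i+2\ell_i$; thus $a_i\geq1$. For a tuple $\mathbf j$ of indices, (P1) and (P2) give
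\begin{equation}\label{eq:ab}
\begin{aligned}
u_i(\mathbf j)\neq0\quad&\Longrightarrow\quad \min\mathbf j<a_i-1\ \text{ and }\ \max\mathbf j\geq b_i,\\
(\partial z_i)(\mathbf j)\neq0\quad&\Longrightarrow\quad \min\mathbf j\geq a_i\ \text{ or }\ \max\mathbf j<b_i.
\end{aligned}
\end{equation}

Fix $0<\vartheta<1/(2\Lambda)$. For a word $\omega$ of length $j\leq J$ in the alphabet $\{\pm1\}^r$, let $Q_\omega$ be the cube of radius $\vartheta^j$ with center $c_\omega=\frac12\sum_k\vartheta^{k-1}\omega_k$. The empty word gives $[-1,1]^r$. The $\Lambda$-dilates of the $2^r$ children of $Q_\omega$ are disjoint, lie in the interior of $Q_\omega$ and avoid $c_\omega$. For a finite set $A'$, let $\omega(A')$ be the longest word whose cube contains $A'$, or the empty word if there is none. Let $j(A')$ be its length.

The new pattern is indexed by the pairs $(i,\nu)$, where $\nu$ is a word of length $a_i$; the corresponding cube is $Q_\nu$. If $\omega$ begins with $\nu$ and has length at least $b_i$, let $\chi_{i,\nu}(\omega)=\pm1$ be the product of the coordinates of the letter $\omega_{b_i}$. Otherwise let $\chi_{i,\nu}(\omega)=0$. For given $i$ and $\omega$, at most one $\nu$ has $\chi_{i,\nu}(\omega)\neq0$.

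\medskip
\textbf{Third step: the cochains.} Define
$$\phi_{i,\nu}(A_0,\dots,A_{m-1})=\chi_{i,\nu}(\omega(A_0))\;u_i\big(0,j(A_0),\dots,j(A_{m-1})\big)$$
and $u'_{i,\nu}=(\phi_{i,\nu}\smallsmile\beta_{Q_\nu})\circ\sd$. This cochain is alternating. It satisfies (P1) by~\eqref{eq:supp}, it satisfies (P3) because of the factor $\chi_{i,\nu}$, and the first half of (P4) is clear.

Consider a flag $A_0\se\dots\se A_{m+2r}$ and put $\mathbf j=(j(A_0),\dots,j(A_m))$. Then
$$d\phi_{i,\nu}(A_0,\dots,A_m)=\chi_{i,\nu}(\omega(A_0))\,\big(u_i(\mathbf j)-du_i(0,\mathbf j)\big).$$
Indeed, by~\eqref{eq:ab} the term omitting $A_0$ vanishes unless $j(A_1)\geq b_i$, and in that case $\chi_{i,\nu}$ takes the same value on $\omega(A_1)$ and $\omega(A_0)$. If $\beta_{Q_\nu}(A_m,\dots,A_{m+2r})\neq0$, then $A_m$ lies in the parent of $Q_\nu$ by~\eqref{eq:supp}. Thus $\min\mathbf j\geq a_i-1$ and $u_i(\mathbf j)=0$. Summing over $(i,\nu)$, each flag contributes at most $\Delta$. Therefore $\Delta'\leq(m+2r+1)!\,\Delta$.

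\medskip
\textbf{Fourth step: the chains.} Let $\omega$ be a uniformly random word of length $J$. Let $\iota_\omega$ map an index $j$ to the center of the cube of the prefix of $\omega$ of length $j$. Consider the cycle
$$\zeta_{i,\nu}=\EE\big[\chi_{i,\nu}(\omega)\,\iota_\omega(\partial z_i)\big].$$
The tuples with $\max\mathbf j<b_i$ average out, so $\zeta_{i,\nu}$ lies in $Q_\nu$ by~\eqref{eq:ab}. Furthermore, $\zeta_{i,\nu}$ is annihilated by the projection that forgets any one coordinate $s$. Indeed, flipping the $s$-th coordinate of $\omega_{b_i}$ changes the sign of $\chi_{i,\nu}$ and only affects the $s$-th coordinate of $\iota_\omega$.

Given $\tau=(x_0,\dots,x_{m-1})$, form the shuffle product of the simplex $(0,\dots,m-1)$ with $r$ copies of the simplex $(-,0,+)$. This is the signed sum of the maximal increasing paths in $\{0,\dots,m-1\}\times\{-,0,+\}^r$. Send the vertex $(l,\theta)$ to the point whose $s$-th coordinate is $x_l^s$ if $\theta_s=0$, and $\pm2$ if $\theta_s=\pm$. Call the resulting chain $\Theta(\tau)$, and set $z'_{i,\nu}=\Theta(\zeta_{i,\nu})$. The triangle inequality gives $Z'\leq CZ$.

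As $\zeta_{i,\nu}$ is a cycle, $\partial z'_{i,\nu}$ consists of the terms where one factor $(-,0,+)$ is replaced by $(0,+)$, $(-,0)$ or $(-,+)$. Those of the first two kinds fall short of $Q_\nu$. Those of the third kind forget a coordinate and hence cancel. This proves (P2).

\medskip
\textbf{Fifth step: the pairing.} Let $\omega$ begin with $\nu$, and let $\tau=\iota_\omega(\mathbf j)$ be an $m$-tuple with $\min\mathbf j\geq a_i$. Consider a set of vertices on one path of $\Theta(\tau)$. The root $\pm x^s$ confines it exactly when none of its vertices has $\theta_s=\pm$. If none of these $2r$ roots confines it, then it contains both points $\pm2\cdot\one$ because the path is increasing, and so it encloses $6Q_\nu$. All these conditions are stable under small perturbations, and no vertex lies on the boundary of a cube of the tree. This gives the second half of (P4).

Now take a flag of $\sd\,\Theta(\tau)$ on which $\phi_{i,\nu}\smallsmile\beta_{Q_\nu}$ is non-zero. By~\eqref{eq:supp}, its first $m$ vertices have $\theta=0$, so they are the vertices of $\tau$. Each of the remaining $2r$ vertices must change the colour. Hence each removes exactly one of the $2r$ confining roots $\pm x^s$, in the order of the colours. There is exactly one path, and one ordering of its $2r$ remaining vertices, for which this happens. Therefore
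$$u'_{i,\nu}(\Theta(\tau))=\pm\phi_{i,\nu}(\sd\,\tau)=\pm\chi_{i,\nu}(\omega)\,u_i(0,\mathbf j),$$
with a sign depending only on $m$ and $r$. For the second equality, note that $j(\cdot)$ assigns to a subset of $\tau$ its least index. Since $u_i$ is alternating, only the strictly decreasing ordering of $\mathbf j$ contributes.

The tuples of $\partial z_i$ that averaged out have $u_i(0,\mathbf j)=0$. Since $\sum_\nu\chi_{i,\nu}(\omega)^2=1$, we obtain
$$\pm\sum_\nu u'_{i,\nu}(z'_{i,\nu})=u_i(0*\partial z_i)=u_i(z_i)-du_i(0*z_i).$$
Finally $\sum_i|du_i(0*z_i)|\leq\Delta Z$, and hence $S'\geq S-\Delta Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pattern}]
We start with Brooks counting functions on the line. For $1\leq i\leq k$, let $Q_i=[20i-1,20i+1]$ and let $z_i$ be the pair $(0,20k+20)$. Let $u_i(x,y)$ be the sign of $y-x$ if $(x,y)$ encloses $6Q_i$, and $0$ otherwise. Then $du_i$ vanishes on triples avoiding $6Q_i$, and these intervals are disjoint. Thus $\Delta\leq9$, $Z=k^{1/p}$ and $S=k$.

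After rescaling, we have patterns of degree one on $\RR$ with $\Delta,Z\leq1$ and $S$ arbitrarily large. Lemma~\ref{lem:step}, applied repeatedly with $\RR$ in place of $\fa$, gives the same in every degree $m\geq1$. We apply it once more, to $\fa$ and $m=n-2r$.
\end{proof}

\section{A counting cochain for the lattice}
Fix $n>2r$ and a pattern as in Proposition~\ref{prop:pattern}. Changing the signs of some $z_i$, we assume $u_i(z_i)\geq0$ for all $i$. The points $q_i^\pm=c_i\pm2\ell_i\one$ are called \textbf{sites}, and $\Sigma$ denotes the set of sites. Choose $0<\delta<\min\ell_i$ so small that:
\begin{itemize}
\item distinct sites are more than $2\delta$ apart;
\item $u_i$ is constant on the $2\delta$-neighbourhood of each tuple of $z_i$;
\item no $w\neq1$ in $W$ maps a point $2\delta$-close to $4\ell_i\one$ to another such point.
\end{itemize}
Choose also a bounded Borel set $\cO\se\mathcal D$ of measure at least $1-1/(5|\Sigma|)$.

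We shall dilate the pattern by a large factor $D$, and we put $\rho=D^{-r-1}$. The symbols $O(\cdot)$ and $o(\cdot)$ refer from now on to $D\to\infty$, all other parameters being fixed. For $g\in G$, define $\pi_g\colon X\to\fa$ by requiring $g\exp(D\pi_g(x))o$ to be the projection of $x$ to $F_g$. For $\Omega\se\fa$ and small $\rho'$, consider the tube
$$\cT(\Omega,\rho')=\big\{y\in G:\ d(y,N)\leq\rho',\ \pi_1(yo)\in\Omega\big\}.$$
By $A$-invariance, its measure is $v(\rho')D^r|\Omega|$, where $v(\rho')$ is comparable to $(\rho')^{\dim G/N}$. We put $\lambda=1/(v(\rho)D^r)$, which tends to infinity polynomially in $D$.

\medskip

A \textbf{marking} is a finite set $P\se\cO$ in which every point $y$ is given a site $q(y)$ and a family of signs $\varepsilon_i(y)$, one for each index $i$. We extend these labels $\Gamma$-invariantly to $\Gamma P$, whose elements are the \textbf{markers}.

Let $\rho\leq\rho'\leq2\rho$. We say that $(g,\rho')$ \textbf{displays} $i$ if both of the following hold:
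\begin{itemize}
\item every marker $y\in g\cT(5Q_i,\rho')$ satisfies $|\pi_g(yo)-q(y)|\leq\delta$;
\item exactly one of these markers, $y^+$, has site $q_i^+$, and exactly one, $y^-$, has site $q_i^-$.
\end{itemize}
In that case we set
$$\xi_i(g,\rho')=\varepsilon_i(y^+)\,\varepsilon_i(y^-)\;\kappa(y^+)e\ \in E,$$
and otherwise $\xi_i(g,\rho')=0$. For a flat $F=F_g$ and $\tau\in X^n$, define
\begin{equation}\label{eq:b}
b_F(\tau)=\frac1{\delta^r\rho}\sum_{w\in W}\sum_i\int_\rho^{2\rho}\!\!\int_\fa u_i\big(\pi_{gw}(\tau)-t\big)\;\xi_i\big(gw\exp(Dt),\rho'\big)\,dt\,d\rho'.
\end{equation}
By (P3), this is bounded independently of $D$, $F$ and the marking. It depends on $g$ only through $F$, and $b_{\gamma F}(\gamma\tau)=\gamma b_F(\tau)$ for $\gamma\in\Gamma$.

\begin{lem}\label{lem:db}
We have $\|db_F\|\leq C_1:=(n+1)2^r|W|$.
\end{lem}

\begin{proof}
The cochain $db_F$ is given by~\eqref{eq:b} with $du_i$ in place of $u_i$. Fix $g$, $\rho'$ and $x\in\fa$. Consider the set of those $t$ for which $(g\exp(Dt),\rho')$ displays some $i$ with $x-t\in Q_i$. In view of (P3) and $\Delta\leq1$, it suffices to show that this set has diameter at most $2\delta$.

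Let $(t,i)$ and $(t',i')$ be two such pairs, with $\ell_{i'}\leq\ell_i$. The second pair provides a marker $y$ with $q(y)=q_{i'}^+$ and $|\pi_g(yo)-t'-q(y)|\leq\delta$. Then
$$|\pi_g(yo)-t-c_i|\leq\delta+3\ell_{i'}+\ell_i\leq5\ell_i.$$
The first display condition for $(t,i)$ thus applies to $y$ and gives $|\pi_g(yo)-t-q(y)|\leq\delta$. Hence $|t-t'|\leq2\delta$.
\end{proof}

\begin{lem}\label{lem:indep}
Fix $R$. If $\tau\in X^n$ lies within distance $R$ of both $F$ and $F'$, then $\|b_F(\tau)-b_{F'}(\tau)\|=o(1)$. This is uniform in $\tau$, $F$, $F'$ and in all markings with $|P|\leq2\lambda$.
\end{lem}

\begin{proof}
Write $F=F_g$ and $F'=F_{hg}$ with $h$ as in Lemma~\ref{lem:two}. We compare the integrands of~\eqref{eq:b} for $g$ and $hg$. Since the function $\dep$ is defined in a $W$-invariant way, it is enough to treat one index $i$ and $w=1$.

By (P3), only the $t$ in a bounded neighbourhood of the $n$ points $\pi_g(\tau)$ matter. As $h$ moves $\tau$ by a bounded amount, $\pi_{hg}(\tau)=\pi_g(\tau)+O(1/D)$. By (P4), the two factors $u_i$ therefore agree outside a set of $t$ of measure $O(1/D)$.

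Suppose that $u_i(\pi_g(\tau)-t)\neq0$. By (P1), we have $\dep(Dx)\geq\ell_iD$ for all $x\in t+5Q_i$. Hence $h^{\pm1}$ moves every marker involved in either factor $\xi_i$ by $O(\eta)$, where $\eta=e^{-\ell_iD}$. The two factors $\xi_i$ thus agree unless one of these markers $y$ is exceptional in one of two ways: $d(y,gN)$ is $O(\eta)$-close to $\rho'$, or $\pi_g(yo)-t$ is $O(\eta)$-close to the boundary of $5Q_i$ or of a $\delta$-cube about a site.

As $t$ varies, all the markers involved lie in $O(D^r)$ unit balls. Since $\cO$ is bounded, there are $O(\lambda D^r)$ of them. The exceptional pairs $(t,\rho')$ therefore contribute $O(\lambda D^r\eta/\rho)=o(1)$.
\end{proof}

\begin{prop}\label{prop:f}
If $\hb^n(\Gamma,E)$ is Hausdorff, then there is $C_2$, \emph{independent of the pattern}, with the following property. Fix $R$. For large $D$ and every marking with $|P|\leq2\lambda$, there is an equivariant $f\colon\Gamma^n\to E$ with $\|f\|\leq C_2$ such that, uniformly,
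$$df(\sigma)=db_F(\sigma o)+o(1)$$
whenever $\sigma o$ lies within distance $R$ of the flat $F$.
\end{prop}

\begin{proof}
We can assume that $R$ exceeds the constants $R_q$ of Lemma~\ref{lem:flat} for $q\leq n$. In each $\Gamma$-orbit of $R$-flat $n$-tuples, choose a tuple $\tau$ and a flat $F$ such that $\tau$ is within distance $R$ of $F$. Let $b(\tau)$ be the average of $b_{\gamma F}(\tau)$ over the finite stabilizer of $\tau$, and extend $b$ equivariantly. By Lemma~\ref{lem:indep}, we have $db=db_F+o(1)$ on tuples within distance $R$ of any flat $F$. By Lemma~\ref{lem:db}, we get $\|db\|\leq C_1+1$ for large $D$.

Now $b\circ\Pi$ is a bounded equivariant cochain on $\Gamma$. By~\eqref{eq:open}, its coboundary $db\circ\Pi$ has a primitive $f_0$ of norm at most $C_0(C_1+1)\|\Pi\|$. Set $f=f_0+db\circ H$ on the tuples whose image in $X$ is $R$-flat, and $f=0$ elsewhere. If $\sigma o$ is $R$-flat, then so are all tuples of $H\sigma$, and
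$$df(\sigma)=db(\Pi\sigma+H\partial\sigma)=db(\sigma o-\partial H\sigma)=db(\sigma o).$$
We can thus take $C_2=(C_1+1)(C_0\|\Pi\|+\|H\|)$.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}
Suppose that $\hb^n(\Gamma,E)$ is Hausdorff. We shall prove $S\leq C_2T$, which contradicts Proposition~\ref{prop:pattern}.

We choose the marking at random. Let $P$ be a Poisson process of intensity $\lambda$ on $\cO$, and let all sites and signs be independent and uniform. Then $|P|\leq2\lambda$ with probability $1-o(1)$. Independently, let $\Gamma g$ be distributed according to $\mu$.

We call \textbf{test points} the centers $c_i$ and the vertices of the chains $z_i$. Let $Q_*$ be a cube containing all sites, as well as the $1$-neighbourhood of every set $w(t+5Q_i)$ that comes within distance $1$ of a test point. Put
$$\cT=\cT(Q_*,2\rho),\qquad \cT_q=\cT\big(q+[-\delta/2,\delta/2]^r,\rho\big)\quad(q\in\Sigma).$$
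Thus $\lambda|\cT|=O(1)$ and $\lambda|\cT_q|=\delta^r$. Let $\cG(g)$ be the event that $g\cT$ contains exactly $|\Sigma|$ markers, that they lie in distinct $\Gamma$-orbits, and that each $g\cT_q$ contains one with site $q$.

\begin{lem}\label{lem:good}
The probability $\PP(\cG)$ is bounded away from zero as $D\to\infty$.
\end{lem}

\begin{proof}
The tube $\cT$ is covered by $O(D^r)$ sets $aN_1B_{2\rho}$, where $a\in A$ and $N_1\se N$ is a fixed compact set. Let $y,h\in G$ be such that $y$ is further than a suitable constant from $h\cT$. Applying Lemma~\ref{lem:return}(i) to each of these sets, we find
\begin{equation}\label{eq:miss}
\mu\big\{\Gamma g:\ gy\in\Gamma\cO\ \text{ and }\ \Gamma gy\text{ meets }gh\cT\big\}=O(D^r\rho)=o(1).
\end{equation}
Call $y\in\cT$ \emph{simple} for $g$ if $gy\in\Gamma\cO$ and $\Gamma gy\cap g\cT=\{gy\}$. We use the same estimate for the pieces of $\cT$ far from $y$, and Lemma~\ref{lem:return}(ii) for the others. Thus each $y$ fails to be simple with probability at most $1/(5|\Sigma|)+o(1)$. By Markov's inequality, for large $D$ there is probability at least $1/2$ that at least half of every $\cT_q$ is simple.

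For such $g$, the simple parts of the $g\cT_q$ project injectively onto disjoint subsets of $\cO$, each of measure at least $\delta^r/(2\lambda)$. The projection of $g\cT$ has measure $O(1/\lambda)$. With probability bounded below, $P$ has exactly one point in each of these subsets, with the correct site, and no other point in the projection of $g\cT$. This implies $\cG(g)$.
\end{proof}

On $\cG(g)$, the pair $(g,\rho)$ displays every $i$. With $y^\pm$ the corresponding markers, we set
$$\Psi_i(g)=\varepsilon_i(y^+)\,\varepsilon_i(y^-)\;\kappa(y^+)e^*\ \in E^*.$$
Outside $\cG(g)$ we set $\Psi_i(g)=0$. Given $g$, $P$ and the sites, the products of signs appearing here are independent and uniform as $i$ varies.

Define $\kappa_g\colon\fa\to\Gamma$ by $\kappa_g(x)=\kappa(g\exp(Dx))$. Given $R$, let $\cN$ be the set of those $\Gamma g$ for which $\kappa_g(x)o$ is within distance $R$ of $g\exp(Dx)o$ for all test points $x$. Since $\mu$ is invariant, the complement of $\cN$ has measure at most some $\epsilon_R$ that is independent of $D$ and tends to zero as $R\to\infty$.

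Put $\bar z_i=c_i*\partial z_i$, so that $z_i-\bar z_i=\partial(c_i*z_i)$. By (P2), all tuples of $\bar z_i$ fall short of $Q_i$. We estimate in two ways the bounded random variable
$$I=\sum_i\int_\cN\Big\langle b_{F_g}\big(\kappa_g(z_i-\bar z_i)\,o\big),\ \Psi_i(g)\Big\rangle\,d\mu.$$

\medskip
\textbf{Lower bound.} Assume $\cG(g)$ and $\Gamma g\in\cN$. For a test point $x$ we have $\pi_g(\kappa_g(x)o)=x+O(1/D)$. Hence only the markers in $g\cT$ play a role in~\eqref{eq:b}. By the third condition on $\delta$, the terms with $w\neq1$ vanish. For $w=1$, the relevant values of $t$ at which $i$ is displayed include all $|t|\leq\delta/2$, and they all satisfy $|t|\leq3\delta/2$.

Averaging over the signs removes the pairing of $\xi_{i'}$ with $\Psi_i$ when $i'\neq i$, whilst $\langle\xi_i,\Psi_i\rangle=1$. For $|t|\leq3\delta/2$ and large $D$, the factor $u_i$ takes the value $u_i(z_i)$ on the image of $z_i$, by the second condition on $\delta$. It vanishes on the image of $\bar z_i$ by (P1). Consequently
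\begin{equation}\label{eq:lower}
\EE\,I\ \geq\ S\,\big(\PP(\cG)-\epsilon_R\big).
\end{equation}

\medskip
\textbf{Upper bound.} Consider a marking with $|P|\leq2\lambda$, and let $f$ be given by Proposition~\ref{prop:f}. Since $z_i-\bar z_i$ bounds a chain on the test points, we have
$$I=\sum_i\int_\cN\big\langle f(\kappa_gz_i),\Psi_i(g)\big\rangle\,d\mu-\sum_i\int_\cN\big\langle f(\kappa_g\bar z_i),\Psi_i(g)\big\rangle\,d\mu+o(1).$$
We bound both sums by quantities not involving $f$, and only then take expectations. The first sum is at most
$$C_2\sum_\tau\int\Big\|\sum_iz_i(\tau)\Psi_i(g)\Big\|\,d\mu.$$
By~\eqref{eq:type} and $Z\leq1$, this has expectation at most $C_2T\,\PP(\cG)$.

For the second sum, fix $i$ and a tuple $\tau$ of $\bar z_i$. We can integrate over all of $\Gamma\backslash G$ at a cost of $C_2\epsilon_R$. There is a root $\alpha=\pm x^s$ such that $\alpha(x-c_i)\leq\ell_i$ for all vertices $x$ of $\tau$, whereas $\alpha(q-c_i)=2\ell_i$ for one of the sites $q=q_i^\pm$. This gap allows us to change the marker at $q$ without disturbing $\tau$. Fix an integer $k$ and a non-zero vector $Y$ in the root space of $-\alpha$, and let
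$$h_l=\exp\big(l\,e^{-D(\alpha(c_i)+3\ell_i/2)}\,Y\big)\qquad(1\leq l\leq k).$$
For every $x\in\fa$ we have
\begin{equation}\label{eq:conj}
\exp(-Dx)\,h_l\exp(Dx)=\exp\big(l\,e^{D(\alpha(x-c_i)-3\ell_i/2)}\,Y\big).
\end{equation}

When $x$ is a vertex of $\tau$, this element tends to the identity. Since translations are continuous in $L^1(G)$, we have $\kappa_{gh_l}\tau=\kappa_g\tau$ outside a set of measure $o(1)$. The invariance of $\mu$ now gives
\begin{equation}\label{eq:avg}
\Big|\int\big\langle f(\kappa_g\tau),\Psi_i(g)\big\rangle\,d\mu\Big|\ \leq\ C_2\int\Big\|\frac1k\sum_{l=1}^k\Psi_i(gh_l)\Big\|\,d\mu+o(1).
\end{equation}

When $|x-q|\leq\delta/2$, on the other hand, the exponential factor in~\eqref{eq:conj} tends to infinity. By the Iwasawa decomposition, the distance between $h_l\cT_q$ and $h_{l'}\cT$ therefore tends to infinity for $l\neq l'$. Integrating~\eqref{eq:miss} over $h_l\cT_q$, the expected number of markers in $gh_l\cT_q$ whose $\Gamma$-orbit meets $gh_{l'}\cT$ is $\lambda|\cT_q|\cdot o(1)=o(1)$. Thus, with probability $1-o(1)$, each non-zero $\Psi_i(gh_l)$ carries a sign that occurs in none of the others. This event does not depend on the signs. By~\eqref{eq:type}, the right hand side of~\eqref{eq:avg} has expectation at most $C_2Tk^{1/p-1}+o(1)$.

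\medskip

Combining these estimates with~\eqref{eq:lower}, and writing $L=\sum_{i,\tau}|\bar z_i(\tau)|$, we arrive at
$$S\,\big(\PP(\cG)-\epsilon_R\big)\ \leq\ C_2T\,\PP(\cG)+C_2L\,\big(\epsilon_R+Tk^{1/p-1}\big)+o(1).$$
The probability $\PP(\cG)$ depends on neither $R$ nor $k$. By Lemma~\ref{lem:good}, it has a positive limit along some sequence $D\to\infty$. We pass to this limit and then let $R$ and $k$ tend to infinity. This yields $S\leq C_2T$, and Theorem~\ref{mainthm} follows.\qed

\end{document}
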